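\documentclass[11pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Aut}{\mathrm{Aut}\,}
\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Embeddings of domains with uncountably many ends]
{Embeddings of planar domains with uncountably many boundary components into $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

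\begin{abstract}
A domain in the Riemann sphere without point boundary components embeds
properly holomorphically into $\C^2$, whatever the number of components.
It is enough that the components which are not weak in the sense of Sario
be dense. This applies to complements of explicit Cantor sets. We also show
that every open Riemann surface embeds properly into $\C^2$ after a suitable
closed discrete subset has been removed.
\end{abstract}

\maketitle

\section{Introduction}

Does every open Riemann surface admit a proper holomorphic embedding into
$\C^2$? This question of Forster and of Bell and Narasimhan is unanswered even
for domains $\Omega\subsetneq\P^1$ in the Riemann sphere. Forstneri\v c and
Wold \cite[Theorem 1.1]{FW} gave a positive answer when $\Omega$ has at most
countably many boundary components and none of them is a point. Our first result
removes the countability assumption.

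\begin{theorem}\label{main}
If no boundary component of a domain $\Omega\subsetneq\P^1$ is a point, then
$\Omega$ admits a proper holomorphic embedding into $\C^2$.
\end{theorem}

The proof works under a weaker, conformally invariant hypothesis. An end of a
Riemann surface of finite genus is \emph{weak} if every injective holomorphic
map from a neighborhood of this end to $\P^1$ has a limit at the end. The notion
goes back to Gr\"otzsch and Sario; see \cite{Sario,Oikawa}. The ends of a planar
domain are its boundary components. A weak component is a point, but a point
need not be weak.

\begin{theorem}\label{general}
Let $R$ be a compact Riemann surface of genus $g\le 1$, and let
$\Omega\subsetneq R$ be a domain of genus $g$ whose non-weak ends are dense in
its space of ends. Let $S\subset\Omega$ be a compact set, possibly empty, with at
most $2-g$ accumulation points. Then $\Omega\setminus S$ admits a proper
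holomorphic embedding into $\C^2$.
\end{theorem}

The hypothesis can be checked by a length--area estimate.

\begin{corollary}\label{cantor}
Let $C\subset[0,1]$ be a Cantor set which contains $0$ and $1$ and has positive
length in every neighborhood of each of its points. Let $\ell_1,\ell_2,\ldots$ be
the lengths of the components of $[0,1]\setminus C$.
\begin{itemize}
\item[\rm(a)] If $\sum 1/\log(1/\ell_i)<\infty$, then $\P^1\setminus C$ embeds
properly holomorphically into $\C^2$.
\item[\rm(b)] If $\sum \ell_i\log(1/\ell_i)<\infty$, then so does
$\P^1\setminus(C\times C)$, where $\R^2=\C$.
\end{itemize}
\end{corollary}

For instance, remove central intervals of length $e^{-4^n}$ at the $n$-th step of
the usual construction to get (a), and of length $4^{-n}$ (the
Smith--Volterra--Cantor set) to get (b).

Finitely connected planar domains were embedded by Globevnik and Stens\o nes
\cite{GS} and, with punctures allowed, by Wold \cite{Wold}. The proof in
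\cite{FW} starts from the He--Schramm uniformization by circle domains
\cite{HS1}, and it covers circle domains in which all but finitely many point
components are limits of discs \cite[Theorem 5.1]{FW}. A proof of Koebe's
conjecture, that every planar domain is conformal to a circle domain, has
recently been announced \cite{OpenAI}. Every infinitely connected domain obtained
by combining these two results is covered by Theorem \ref{general}, and the
converse is false. Indeed, the domains in Corollary \ref{cantor}(a) are rigid
by \cite{HS2}: their only circle models are their M\"obius images, which have no
complementary discs. Nor does uniformization directly give Theorem \ref{main},
since it collapses all but countably many components to points. We make no use
of circle domains.

Cantor sets with embeddable complements were found by Orevkov \cite{Orevkov},
Di Salvo and Wold \cite{DW}, and Alarc\'on and Forstneri\v c \cite{AF}. In those
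papers the set is built together with the embedding, whereas in Corollary
\ref{cantor} it is given in advance. Sets $S$ as in Theorem \ref{general} were
treated by Kutzschebauch and Poloni \cite{KP} when $\Omega$ is $R$ or the
complement of finitely many smoothly bounded regions.

For arbitrary surfaces, of finite or infinite genus, we prove the following.

\begin{theorem}\label{discrete}
Every open Riemann surface $X$ contains a closed discrete set $S$ such that
$X\setminus S$ admits a proper holomorphic embedding into $\C^2$.
\end{theorem}

Earlier results of this kind pass to a subdomain of the same topological type
\cite{AL}, or remove a Cantor set from a compact surface \cite{AF}.

Theorem \ref{general}, which contains Theorem \ref{main}, is proved in
\S\ref{sec:proof}. As in \cite{Wold}, the boundary is pushed out of a ball by an
Anders\'en--Lempert automorphism composed with a shear. The thin wedges at
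infinity come from \cite{FW}, and the device of bringing their vertices back to
$\C^2$ after each step from \cite{AF}. We add two ingredients. In
\S\ref{sec:prel}, circular slit maps close to the identity create boundary points
at which the domain is locally connected. In \S\ref{sec:lemma}, one such point in
each hole is used to push out an otherwise arbitrary boundary; a continuous
selection and Mergelyan's theorem replace the geometry of round discs.
Corollary \ref{cantor} and Theorem \ref{discrete} are proved in
\S\ref{sec:cantor} and \S\ref{sec:punctures}.

We do not settle the problem for all planar domains. What remains are domains
with an infinite open set of weak ends, and among these we treat only the ones
in Theorem \ref{general}. In particular, we cannot answer the following.

\begin{question}
Does the complement of the middle-thirds Cantor set embed properly into $\C^2$?
Does the complement of every closed discrete subset of the disc?
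\end{question}

\section{Preliminaries}\label{sec:prel}

We write $\D_r\subset\C$ and $\B_r\subset\C^2$ for the open disc and ball of
radius $r$ about the origin, with $\D=\D_1$ and $\ol\B_r=\emptyset$ for $r\le0$.
The coordinate projections of $\C^2$ are $\pi_1,\pi_2$, the boundary of a set $A$
is $bA$, and the polynomial hull of $X$ is $\wh X$.

Let $R$ be a compact Riemann surface. A \emph{disc} in $R$ is a simply connected
domain bounded by a real analytic Jordan curve. Let $\Omega\subsetneq R$ be a
domain of the same genus as $R$. A \emph{core} of $\Omega$ is a connected compact
domain $M\subset\Omega$ such that $R\setminus M$ is a finite union of discs with
disjoint closures, each of which meets $R\setminus\Omega$. Since the genera agree,
$\Omega$ is exhausted by cores. Hence the ends of $\Omega$ correspond to the
components of $R\setminus\Omega$, and each component has a neighborhood basis of
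discs $V$ with $bV\subset\Omega$. For such $V$ the set $V\cap\Omega$ is connected.

\begin{definition}
Let $H$ be a disc with $\ol H\cap\Omega=\emptyset$. A point $c\in bH$ is a
\emph{tip} of $H$ (for $\Omega$) if it has arbitrarily small neighborhoods $O$ such
that $O\cap\Omega$ is connected and $O\setminus H\subset\ol\Omega$.
\end{definition}

\begin{definition}
A \emph{model} in $R$ is a triple $(\Omega,\Sigma,f)$, where
\begin{itemize}
\item $\Omega\subset R$ is a domain of the same genus as $R$;
\item $\Sigma=R\setminus(H_1\cup\dots\cup H_m)$, $m\ge1$, where the \emph{holes}
$H_j$ are discs whose closures are disjoint from each other and from $\Omega$, and
a tip $c_j$ is chosen on each $bH_j$;
\item $f=(x,y)$ is a pair of meromorphic functions on $R$ with $x$ nonconstant,
the set $\Pi$ of poles of $f$ in $\Sigma$ lies in $\Omega$, and $f$ is an injective
immersion on $\Sigma\setminus\Pi$.
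\end{itemize}
We put $F=\Sigma\setminus\Omega$. The model is \emph{generic} if the numbers $x(c_j)$
are distinct regular values of $x$ and do not belong to $x(\Pi)$.
\end{definition}

By compactness, $f$ is an injective immersion on $U\setminus\Pi$ for some
neighborhood $U$ of $\Sigma$.

We use three known theorems besides those of Runge, Behnke--Stein and Mergelyan.

\noindent\textbf{Slit theorem} (Gr\"otzsch; see \cite{RW}). \emph{Let
$0\in G\subset\D$ be a domain. Among the injective holomorphic maps
$\rho\colon G\to\D$ with $\rho(0)=0$ and $\rho'(0)>0$ which preserve the outer
boundary component, there is one with maximal $\rho'(0)$. For this map the
components of $\C\setminus\rho(G)$ are $\{|z|\ge1\}$, points, and arcs of circles
centered at $0$.}

\noindent\textbf{Splitting theorem} \cite[Theorem 4.1]{F}. \emph{Let $A,B$ be
compact sets in an open Riemann surface with
$\ol{A\setminus B}\cap\ol{B\setminus A}=\emptyset$, and let $\gamma_k$ be injective
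holomorphic maps converging to $\Id$ on a neighborhood of $A\cap B$. For large $k$
there are injective holomorphic maps $\alpha_k$ and $\beta_k$, converging to $\Id$
on fixed neighborhoods of $A$ and $B$ respectively, such that
$\alpha_k\circ\gamma_k=\beta_k$ near $A\cap B$.}

\noindent\textbf{Anders\'en--Lempert theorem} (in the form of
\cite[Theorem 2.1]{FR}). \emph{Let $\psi_t$, $0\le t\le1$, be a smooth isotopy of
injective holomorphic maps from a neighborhood of a compact set $X\subset\C^2$ to
$\C^2$, with $\psi_0=\Id$. If every $\psi_t(X)$ is polynomially convex, then
$\psi_1$ is a uniform limit on $X$ of automorphisms of $\C^2$.}

The first two lemmas create tips. They are the only place where non-weak ends
are used.

\begin{lemma}\label{tip}
Let $Z\subset\C$ be compact, and assume that $G=\P^1\setminus Z$ is connected and
has a non-weak end. There are injective holomorphic maps
$\gamma_k\colon G\to\P^1$, converging locally uniformly to $\Id$, such that each
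$\gamma_k(G)$ omits the closure of a disc which has a tip for $\gamma_k(G)$.
\end{lemma}

\begin{proof}
We first reduce to the case where some component of $Z$ is not a point. Suppose
that the non-weak end is a point $q$, and let $\rho$ be an injective holomorphic map
near this end without a limit. Take a small disc $V\ni q$ with $bV\subset G$. The set
$\rho(V\cap G)$ lies in one of the two discs bounded by $\rho(bV)$. Gluing that disc
to $\P^1\setminus V$ by $\rho$ gives a sphere. We obtain an injective holomorphic map
$\rho_V\colon\P^1\setminus(Z\cap V)\to\P^1$ whose cluster set at $q$ is a
nondegenerate continuum, disjoint from its image. Normalize it by
$\rho_V(z)=z+O(1/z)$ at $\infty$. By the area theorem, $\rho_V\to\Id$ locally
uniformly off $q$ as $V$ shrinks to $q$. So it suffices to treat $\rho_V(G)$.

Assume now that $Q$ is a component of $Z$ which is not a point, and let
$\chi\colon\P^1\setminus Q\to\D$ be a Riemann map with $\chi(\infty)=0$. Choose discs
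$V_k$ shrinking to $Q$ with $bV_k\subset G$. The domains
$G_k=\chi(\P^1\setminus(Z\cap V_k))$ exhaust $\D$. Let $\rho_k\colon G_k\to\D$ be
their slit maps. Since $\rho_k'(0)\ge1$, Montel's theorem and the Schwarz lemma give
$\rho_k\to\Id$. For $t_k\uparrow1$ the maps
\[
 \gamma_k=\chi^{-1}\circ(t_k\rho_k)\circ\chi
\]
therefore converge to $\Id$. They are defined on $\P^1\setminus(Z\cap V_k)$. This
domain differs from $G$ by a compact subset, whose removal does not affect tips.

Fix $k$ and put $G'=\rho_k(G_k)$, a dense subset of $\D$. Consider closed
rectangles $W\subset\ol\D$ in the coordinates $(\log|z|,\arg z)$. A rectangle is
unicoherent, so a closed subset separates two of its points only if one of its
components does \cite[\S57]{Kur}. Thus $W\cap G'$ is connected if no component of
$W\setminus G'$ separates $W$.

Suppose that all bounded components of $\C\setminus G'$ are points. The remark just
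made applies to every small $W$ with one side on the unit circle. Hence every
boundary point of the disc $\P^1\setminus\chi^{-1}(\ol\D_{t_k})$ is a tip.

Otherwise let $c$ be an endpoint of a nondegenerate slit $J$, and take $W$ centered
at $c$ with a given small angular width. If its radial width is small enough, no
component of $W\setminus G'$ joins the two sides $\arg z=\mathrm{const}$, for a limit
of such components would prolong $J$ beyond $c$. So $W\cap G'$ is connected.
Let $\chi_1$ be a Riemann map of the complement of the analytic arc
$\chi^{-1}(t_kJ)$. Its inverse extends continuously to $\ol\D$, and the endpoint
$\chi^{-1}(t_kc)$ has exactly one preimage $c'\in b\D$. Therefore preimages of
neighborhoods of this endpoint form a neighborhood basis of $c'$ in $\ol\D$.
Replace $\gamma_k$ by $\chi_1^{-1}\circ(t\chi_1)\circ\gamma_k$, with $t<1$ so close to
$1$ that convergence to $\Id$ is preserved. Then $\chi_1^{-1}(tc')$ is a tip of the
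disc $\P^1\setminus\chi_1^{-1}(\ol\D_t)$.
\end{proof}

\begin{lemma}\label{open}
Let $(\Omega,\Sigma,f)$ be a model such that the non-weak ends of $\Omega$ are dense.
Let $M$ be a core with $\Pi\subset\mathring M$, and let $U$ be a neighborhood of
$\Sigma$. There are a generic model $(\wt\Omega,\wt\Sigma,f)$ with $\wt\Sigma\subset U$
and the same pole set $\Pi$, and a biholomorphic map $\tau\colon\Omega\to\wt\Omega$,
such that
\begin{itemize}
\item[\rm(1)] $\tau$ fixes each point of $\Pi$ and is as close to $\Id$ as desired on
a fixed neighborhood of $M$;
\item[\rm(2)] every component of $R\setminus\tau(M)$ contains a hole of $\wt\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Shrink $U$ so that $f$ is an injective holomorphic immersion on $U\setminus\Pi$. Let
$\Sigma^+\subset U$ be a slightly larger compact domain than $\Sigma$. We work in the
open surface $R^*$ obtained by deleting a point of $R\setminus\Sigma^+$.

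Let $V$ be a component of $R\setminus M$ containing no hole. Identify a neighborhood of
$\ol V$ with a domain in $\C$ and apply Lemma \ref{tip} to $Z=V\setminus\Omega$.
For large $k$, both $\gamma_k(V\cap\Omega)$ and the new disc $H$ lie inside the curve
$\gamma_k(bV)$. Choose a disc $V'\Subset V$ containing $Z$, and apply the splitting
theorem with $A=\ol V$ and $B=\Sigma^+\setminus V'$. Put $\tau=\alpha_k\circ\gamma_k$ on
$\Omega\cap V$ and $\tau=\beta_k$ on $\Omega\setminus V'$. For large $k$ this map is
injective, since it sends $\Omega\cap V$ and $\Omega\setminus\ol V$ injectively to
opposite sides of $\beta_k(bV)$. As holes take $\alpha_k(H)$ and the discs close to the
$H_j$ bounded by the curves $\beta_k(bH_j)$. They all have tips, because $\alpha_k$ and
$\beta_k$ are conformal near the respective boundaries. Repeat this for the other
components of $R\setminus M$ without a hole.

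Holomorphic vector fields on $R^*$ can be prescribed at finitely many points.
Compositions of their local flows thus realize all small displacements of a given
finite set by conformal maps close to $\Id$ near $\Sigma^+$. We compose $\tau$ with one
such map to return the points of $\Pi$ to their places, and with another one, fixing
$\Pi$, to make the model generic.
\end{proof}

Distinct ends of an algebraic curve may be asymptotic to each other, so perturbations
need some care at the poles.

\begin{lemma}\label{stable}
Let $x$ be a nonconstant meromorphic function on $R$, let $y$ be meromorphic on a
neighborhood of a compact set $A\subset R$, and let $\Pi$ be the set of poles of
$(x,y)$ in $A$. Assume that $(x,y)$ is an injective immersion on $A\setminus\Pi$.
There is an integer $k$ such that, for every neighborhood $U$ of $A$, the same is true
of $(x,y+u)$ for all sufficiently small $u\in\cO(U)$ vanishing to order $k$ on $\Pi$.
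\end{lemma}

\begin{proof}
Let $p,q\in\Pi$, possibly equal, satisfy $x(p)=x(q)\in\P^1$. In suitable local
coordinates $x$ is $s^a$ near $p$ and $t^b$ near $q$. The pairs of nearby points with
equal $x$ form the branches $(s,t)=(w^b,\omega w^a)$, $\omega^b=1$. On each branch the
difference of the two values of $y$ is a meromorphic germ in $w$. Choose $k\ge1$ at
least as large as the orders of vanishing of all those germs which are not
identically zero.

The immersion property is stable, since $x$ has finitely many critical points.
Suppose that $u_\nu\to0$ and that $(x,y+u_\nu)$ identifies $p_\nu\ne q_\nu$ in
$A\setminus\Pi$, with $p_\nu\to p$ and $q_\nu\to q$. If one of $p,q$ is not in $\Pi$,
then neither is, and $p=q$; this contradicts the immersion property at $p$. If both are
in $\Pi$, we may assume that all pairs lie on one branch, with parameters $w_\nu\to0$.
As $y(p_\nu)\ne y(q_\nu)$, we get $|y(p_\nu)-y(q_\nu)|\ge c|w_\nu|^k$ with $c>0$. But
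$u_\nu(p_\nu)-u_\nu(q_\nu)=o(|w_\nu|^k)$, a contradiction.
\end{proof}

The last lemma is a version of a standard step; compare \cite[\S3]{FW}.

\begin{lemma}\label{discs}
Let $D\subset R$ be a domain and $g\colon D\to\C^2$ an injective holomorphic
immersion whose image lies in an algebraic curve. Let $P\subset\C^2$ be compact and
polynomially convex, let $A\subset D$ be a compact set containing $g^{-1}(P)$, and let
$\Delta\subset D\setminus A$ be a finite union of disjoint closed discs. Assume that
$g$ is unbounded on every component of $D\setminus(A\cup\Delta)$. Then for every closed
ball $B$ there are automorphisms $\phi$ of $\C^2$, arbitrarily close to $\Id$ on
$L=P\cup g(A)$, with $\phi(g(\Delta))\cap B=\emptyset$.
\end{lemma}

\begin{proof}
We first show that $X=L\cup g(\Delta)$ is polynomially convex. Let $\Gamma=\{h=0\}$ be
the curve, $\Gamma_s$ its finite singular set, and $\Gamma^*=\Gamma\setminus\Gamma_s$.
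If $z\notin P\cup\Gamma$, choose a polynomial $q$ with $q(z)=1$ and $|q|<1$ on $P$. The
polynomials $hq^n$ show that $z\notin\wh X$. So $\wh X\subset P\cup\Gamma$.

By Rossi's local maximum principle \cite{Stout}, a point $z\in\wh X\setminus X$ lies in
the hull of $\wh X\cap bO$ for every small neighborhood $O$ of $z$. Let $z\in\Gamma^*$,
and write $\Gamma$ locally as a graph. A proper closed subset of a circle is
polynomially convex, so $\wh X$ contains all small circles about $z$ in $\Gamma$.
Thus $\wh X\cap(\Gamma^*\setminus X)$ is a union of bounded components $W$ of
$\Gamma^*\setminus X$.

No such $W$ exists. If $\ol W$ meets $g(A\cup\Delta)\cap\Gamma^*$, then $W$ contains the
image of a point of $D\setminus(A\cup\Delta)$. It then contains the image of a whole
component of this set, up to finitely many points, and so it is unbounded. Otherwise
$\ol W\setminus W$ lies in the polynomially convex set $P\cup\Gamma_s$, and the maximum
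principle puts $W$ there too, which is absurd. Hence $\wh X\setminus X$ is finite, and
it is empty by the local maximum principle.

The same argument applies if the discs of $\Delta$ are shrunk concentrically or omitted.
In particular $L$ is polynomially convex, and so is its union with any finite set.
Move the images of the centers of the discs out of $B$ along disjoint paths in the
connected set $\C^2\setminus L$. The Anders\'en--Lempert theorem gives an automorphism
$\phi_2$, close to $\Id$ on $L$, sending these points out of $B$. Each disc of
$g(\Delta)$ has a tubular neighborhood which is biholomorphic to a bidisc and misses
$L$ and the other neighborhoods. Contract these bidiscs linearly towards their centers,
keeping a neighborhood of $L$ fixed. The same theorem gives $\phi_1$, as close to $\Id$
on $L$ as we wish, which maps $g(\Delta)$ into $\phi_2^{-1}(\C^2\setminus B)$. Take
$\phi=\phi_2\circ\phi_1$.
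\end{proof}

\section{The main lemma}\label{sec:lemma}

\begin{lemma}\label{push}
Let $(\Omega,\Sigma,f)$, $f=(x,y)$, be a generic model. Let $P\subset\C^2$ be a compact
polynomially convex set and $K\subset\Omega\setminus\Pi$ a compact set with
$\Sigma\cap f^{-1}(P)\subset\mathring K$. Let $M$ be a core of $\Omega$ such that
$K\cup\Pi\subset\mathring M$ and every component of $R\setminus M$ contains a hole.
Given a closed ball $B$ and $\epsilon>0$, there are a model $(\Omega,\Sigma,\wt f)$, with
$\wt f=(x,\wt y)$ and the same pole set $\Pi$, and $\psi\in\Aut\C^2$ such that
\begin{itemize}
\item[\rm(1)] $\Sigma\cap\wt f^{-1}(P)\subset\mathring K$;
\item[\rm(2)] $|\psi-\Id|<\epsilon$ on $P$, and $|\psi\circ\wt f-f|<\epsilon$ on $K$;
\item[\rm(3)] $\psi(\wt f(F))\cap B=\emptyset$, where $F=\Sigma\setminus\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: sending the tips to infinity.}
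Choose a coordinate $w_j$ centered at $c_j$ in which $\Sigma$ is $\{\Re w_j\ge0\}$. By
the Riemann--Roch theorem there is a meromorphic function $\mu_j$ on $R$ whose only pole
in $\Sigma$ is $c_j$, with $\mu_j=1/w_j+O(1)$. After adding a constant,
$\Re\mu_j\ge1$ on $\Sigma\setminus\{c_j\}$. Choose closed Jordan domains
$H_j'\subset H_j\cup\{c_j\}$ which agree near $c_j$ with the closed sector
$|\arg w_j|\ge3\pi/4$, and put $\Sigma'=R\setminus\bigcup_j\mathring H_j'$. We take them so
large that $f$ is an injective holomorphic immersion on $\Sigma'\setminus\Pi$, that
$\Sigma'\cap f^{-1}(P)\subset\mathring K$, and that $\mu_j$ maps
$\Sigma'\setminus\{c_j\}$ into $\C\setminus(-\infty,0]$.

The set
\[
 E_j=\bigl\{b\in\C: f(c_j)+(0,b)\in P\cup f\bigl(\Sigma'\setminus(\Pi\cup\{c_j\})\bigr)\bigr\}
\]
is the union of a polynomially convex compact set and a finite set. Its complement is
therefore connected, and it contains $0$. Fix distinct numbers $\omega_j$ of modulus one.
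Choose a path $[0,\infty)\to\C\setminus E_j$ which starts at $0$ and equals $\omega_jt$ for
large $t$. By Weierstrass approximation in the variable $t/(1+t)\in[0,1]$, there is a
polynomial $q_j$ with $q_j(0)=0$ such that
\[
 p_j(t)=\omega_jt+q_j\Bigl(\frac{t}{1+t}\Bigr)
\]
omits $E_j$ on $[0,\infty)$. Choose a rational $\alpha\in(0,1/2)$ so small that the closed
sector $\Lambda=\{|\arg t|\le\pi\alpha\}$ satisfies $p_j(\Lambda)\cap E_j=\emptyset$ for all
$j$, and that the sectors $\omega_j\Lambda$ meet only at $0$. The sets $p_j(\Lambda)$ are
closed.

For $\delta>0$ and $0\le\lambda\le1$ put
\[
 v_\lambda=\sum_{j=1}^m p_j\Bigl(\delta\Bigl(\frac{\mu_j}{1+\lambda\mu_j}\Bigr)^{\alpha}\Bigr).
\]
The fractions omit $(-\infty,0]$, and we use principal powers. The $j$-th term is
holomorphic near $\Sigma'\setminus\{c_j\}$ with values in $p_j(\Lambda)$, and for
$\lambda>0$ it extends across $c_j$. As $\delta\to0$ it tends to $0$, uniformly in $\lambda$
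and uniformly near each compact subset of $\Sigma'\setminus\{c_j\}$.

Let $W_j$ be small discs about the points $x(c_j)$, whose closures are disjoint and miss
$x(\Pi)$ and the critical values of $x$. Let $U_j$ be the component of $x^{-1}(W_j)$
containing $c_j$. Let $k$ be given by Lemma \ref{stable} for $f$ on
$\Sigma'\setminus\bigcup_jU_j$. Choose $e_\lambda$ so that $v_\lambda-e_\lambda$ vanishes to
order $k$ on $\Pi$, taking it in a fixed finite dimensional space of meromorphic functions
on $R$ without poles in $\Sigma'$, and depending linearly on the jets of $v_\lambda$ along
$\Pi$. Then $e_\lambda$ is continuous in $\lambda$, and tends to $0$ with $\delta$ uniformly
in $\lambda$. Set
\[
 \eta_\lambda=y+v_\lambda-e_\lambda,\qquad g_\lambda=(x,\eta_\lambda).
\]
The map $g_\lambda$ is defined on $\Sigma'\setminus\Pi$, with the tips excluded if
$\lambda=0$. If first the $W_j$ and then $\delta$ are small enough, then for all $\lambda$
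\begin{equation}\label{eq:g}
\begin{gathered}
 g_\lambda\text{ is an injective immersion},\\
 g_\lambda^{-1}(P)\subset\mathring K,\qquad |g_\lambda-f|<\epsilon/2\ \text{ on }K.
\end{gathered}
\end{equation}
Indeed, on $\Sigma'\setminus\bigcup_jU_j$ this follows from Lemma \ref{stable} and the fact
that the closed set $f(\Sigma'\setminus(\mathring K\cup\Pi))$ has positive distance from $P$.
On $U_j\cap\Sigma'$ the function $x$ is a coordinate, and $g_\lambda$ is uniformly close to the
set $f(c_j)+\{0\}\times p_j(\Lambda)$. This set has positive distance from $P$ and from
$f(c_j)+\{0\}\times E_j$. At all other points of $\Sigma'$ over $W_j$, the map $g_\lambda$ is
close to the latter set. This proves \eqref{eq:g}.

Write $g=g_0$ and $\eta=\eta_0$. Let $A$ be $M$ with small open discs about the points of
$\Pi$ removed, so that $K\subset A$, and put $L=P\cup g(A)$.

\emph{Step 2: the projection of the boundary near infinity.}
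Near $c_j$ use the variable $t=w_j^{-\alpha}$. Then $\Sigma$ and $\Sigma'$ correspond to
$|\arg t|\le\pi\alpha/2$ and $|\arg t|\le3\pi\alpha/4$, and $\eta=\delta\omega_jt+O(1)$. By the
Cauchy estimates, $d\eta/dt$ is close to $\delta\omega_j$ on the convex set
\[
 N_j=\{|\arg t|<2\pi\alpha/3,\ \Re t>t_0\}
\]
if $t_0$ is large. So $\eta$ is injective on $N_j$, and $\eta(N_j)\subset\omega_j\Lambda\setminus\{0\}$.
Hence $\eta$ is injective on the open set $N=\bigcup_jN_j\subset R$. Since the $c_j$ are tips, we may
also assume that $N\cap\Sigma\subset\ol\Omega$.

Let $F_*=F\setminus\{c_1,\dots,c_m\}$. The function $\eta$ is proper on $F_*$, and
$F_*\setminus N$ is compact. Choose $r$ with $\pi_2(L)\cup\eta(F_*\setminus N)\subset\D_r$, and put
\[
 T=\eta(F_*)\setminus\D_r .
\]
This set is closed and nowhere dense. Over it, $g(F_*)$ is the graph
$\{(\xi(z),z):z\in T\}$ of a bounded continuous function $\xi$.

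Call a point \emph{free} if it lies in an unbounded component of $\C\setminus(\ol\D_r\cup T)$. We
claim that every $z\notin T$ of large modulus is free. Choose a neighborhood $O_j$ of $c_j$ such
that $O_j\cap\Omega$ is connected, lies in $N_j$, and satisfies $|\eta|>r$. Its image is connected
and unbounded and misses $T$, so it consists of free points. The points $\eta(t)$ with
$t\in N_j\setminus\Sigma$ and $|t|$ large are free as well: follow the ray $\arg t=\mathrm{const}$.
As $\eta$ is bounded where $t$ is bounded, this proves the claim for $z\in\eta(N)$.

Suppose that $z\notin\eta(N)$. The circle about $0$ through $z$ meets $\eta(N\cap\Sigma)$ in a
nonempty compact subset of the open set $\eta(N)$, and this subset contains all points of $T$ on
the circle. Moving from $z$ along the circle we therefore reach $\eta(N)\setminus T$ without
meeting $T$. The claim follows.

Let $Y$ be the closed set of points which are not free. We have found $r_1>r$ such that
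\begin{equation}\label{eq:Y}
 \ol\D_r\cup T\subset Y\subset\ol\D_{r_1}\cup T .
\end{equation}
The interior of $Y$ lies in $\ol\D_{r_1}$. For every $r_2$ the set $Y\cap\ol\D_{r_2}$ has connected
complement.

\emph{Step 3: pushing out the compact part.}
The set $C=\{p\in F_*:|\eta(p)|\le r_1\}$ is compact. It lies in the domain
$D=R\setminus(\Pi\cup\bigcup_jH_j')$ and misses $M$. For each component $V$ of $R\setminus M$ the set
$V\setminus C$ is connected. Indeed, $V\cap\Omega$ is connected, the set $F\setminus C$ lies in
$\ol\Omega$, and each hole $H_j\subset V$ is attached to the point $c_j\in F\setminus C$.
Consequently $C$ is contained in a finite union $\Delta\subset D\setminus M$ of disjoint closed discs.

The components of $D\setminus(A\cup\Delta)$ are punctured discs about the points of $\Pi$, and the
sets $V\setminus(\Delta\cup\bigcup_jH_j')$. The map $g$ is unbounded on each of them, because every
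$V$ contains a tip. Since $\alpha$ is rational, $\eta$ is algebraic over $\C(x)$, so $g(D)$ lies in
an algebraic curve. Lemma \ref{discs} gives $\phi\in\Aut\C^2$ with $|\phi-\Id|<\epsilon/2$ on $L$
such that the polynomially convex compact set $P'=\phi^{-1}(B)$ misses $g(C)$.

\emph{Step 4: pushing out the rest by a shear.}
The set
\[
 \mathcal U=\{(z,a)\in T\times\C:(\xi(z)+a,z)\notin P'\}
\]
is open in $T\times\C$. Its slices $\mathcal U_z$ are connected, since $P'$ is polynomially convex.
They all contain a fixed large number $a_0$. They contain $0$ for $|z|\le r_1$ by Step 3, and hence
for $|z|\le r_1'$ with some $r_1'>r_1$.

For each closed arc $I$ of the unit circle with rational angles as endpoints, the set of radii $s$
with $sI\subset T$ is closed and nowhere dense. By Baire's theorem there is $s\in(r_1,r_1')$ such that
$T_s=T\cap\{|z|=s\}$ is totally disconnected. For $z\in T_s$ choose a path in $\mathcal U_z$ from $0$
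to $a_0$. It also lies in $\mathcal U_{z'}$ for all $z'\in T$ near $z$. Being compact and totally
disconnected, $T_s$ can thus be covered by finitely many \emph{disjoint} open sets $Q_i\subset\C$,
each with a path $a_i\colon[0,1]\to\C$ ($i\ge1$) from $0$ to $a_0$ which lies in $\mathcal U_z$ for
all $z\in T\cap Q_i$. For small $d>0$ the $Q_i$ cover $T\cap\{s\le|z|\le s+d\}$. In view of
\eqref{eq:Y}, the formula
\[
 h_0(z)=\begin{cases}
 0, & |z|\le s,\\
 a_i\bigl((|z|-s)/d\bigr), & s\le|z|\le s+d,\ z\in Q_i,\\
 a_0, & |z|\ge s+d
 \end{cases}
\]
defines a continuous function on $Y$. It vanishes on the interior of $Y$, and
\[
 \bigl(x(p)+h_0(\eta(p)),\,\eta(p)\bigr)\notin P'\qquad\text{for all }p\in F_*.
\]
Choose $r_2>r_1$ with $\pi_2(P')\subset\D_{r_2}$. By Mergelyan's theorem, $h_0$ is a uniform limit of
polynomials $h$ on $Y\cap\ol\D_{r_2}$. Let $\sigma(z_1,z_2)=(z_1+h(z_2),z_2)$. If the approximation is
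close enough, then $\sigma\circ g$ avoids $P'$ on the compact set $F_*\cap\{|\eta|\le r_2\}$. On the
rest of $F_*$ it does so by the choice of $r_2$. Moreover, $\sigma$ is as close to $\Id$ on $L$ as we
wish. So $\psi=\phi\circ\sigma$ can be made to satisfy
\begin{equation}\label{eq:psi}
 \psi(g(F_*))\cap B=\emptyset,\qquad|\psi-\Id|<\epsilon/2\ \text{ on }L .
\end{equation}

\emph{Step 5: bringing the tips back.}
As $\lambda\to0$, the maps $g_\lambda$ converge to $g$ uniformly on compact subsets of $F_*\cup K$.
Also $|\eta_\lambda(p)|\to\infty$ as $(\lambda,p)\to(0,c_j)$ with $p\in\Sigma$. Since $\psi^{-1}(B)$ is
compact, \eqref{eq:g} and \eqref{eq:psi} show that (1)--(3) hold for $g_\lambda$ in place of $\wt f$
when $\lambda>0$ is small. The function $v_\lambda-e_\lambda$ is then holomorphic near $\Sigma$. By the
Behnke--Stein theorem we can approximate it near $\Sigma$, with interpolation to any given order on
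$\Pi$, by a meromorphic function $u$ on $R$ with poles in the holes. By Lemma \ref{stable}, applied to
$g_\lambda$ on $\Sigma$, the map $\wt f=(x,y+u)$ defines a model. Conditions (1)--(3) survive a
uniformly small perturbation.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{general}}\label{sec:proof}

We prove the following statement, in which the genus of $R$ is arbitrary.

\begin{theorem}\label{model}
Let $(\Omega,\Sigma,f)$, $f=(x,y)$, be a model such that the non-weak ends of $\Omega$ are dense. Let
$S$ be a compact set with $\Pi\subset S\subset\Omega$. Assume either that $S=\Pi$, or that $x$ has degree
at most two and every accumulation point of $S$ is a pole of $x$. Then $\Omega\setminus S$ admits a
proper holomorphic embedding into $\C^2$.
\end{theorem}

The points of $S$ will be turned into poles one at a time. For this we use the birational maps of
Kutzschebauch and Poloni \cite{KP}, corrected so as to be close to the identity.

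\begin{lemma}\label{puncture}
In the situation of Theorem \ref{model}, let $s\in S\setminus\Pi$. There is a model
$(\Omega,\Sigma,\wt f)$, $\wt f=(x,\wt y)$, whose pole set lies between $\Pi\cup\{s\}$ and $S$. If
$|x(s)|>r$, it can be chosen together with an automorphism $\kappa$ of $\C^2$ preserving $z_1$ so that
\[
 \kappa\circ\wt f=\Theta\circ f\ \text{ where }|x|\le r,\qquad
 \Theta(z_1,z_2)=(z_1,\,A(z_1)z_2+B(z_1)),
\]
with $A-1$ and $B$ holomorphic and arbitrarily small on $\ol\D_r$.
\end{lemma}

\begin{proof}
Put $a=x(s)$. If $\Sigma\cap x^{-1}(a)\subset S$, take $\kappa=\Id$ and $\wt y=y+\delta/(x-a)$, with a
small $\delta\ne0$ which cancels no pole of $y$. Otherwise $x^{-1}(a)$ consists of two simple points
$s$ and $s'$, with $s'\in\Sigma\setminus S$ and $b:=y(s')\ne y(s)$. Then $\wt y=(y-b)/(x-a)$ has a pole
at $s$ and none at $s'$. As $dx(s')\ne0$, we again have a model. If $|a|>r$, take
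$\kappa(z_1,z_2)=(z_1,b+e^{v(z_1)}z_2)$, where the polynomial $v$ approximates a branch of
$\log(z_1-a)$ on $\ol\D_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Exhaust $X=\Omega\setminus S$ by compact sets $X_n$, with $X_0=\emptyset$. We regard $\Omega$ and its
subsets $S$, $X_n$ as fixed abstract objects. The conformal embedding of $\Omega$ in $R$ changes at
each step, and we identify $\Omega$ with its current image. The function $x$ on $R$ never changes.

At stage $n$ we shall have a model $(\Omega,\Sigma_n,f_n)$, with pole set $\Pi_n$, which satisfies the
hypotheses of the theorem. We shall also have $\Phi_n\in\Aut\C^2$, a compact set $K_n$ with
$X_n\subset K_n\subset X$, and numbers $r_n,\epsilon_n>0$. Writing
\[
 G_n=\Phi_n\circ f_n,\qquad P_n=\Phi_n^{-1}(\ol\B_n),\qquad F_n=\Sigma_n\setminus\Omega,
\]
we require the following; the last two conditions apply for $n\ge1$.
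\begin{itemize}
\item[(a$_n$)] $\Sigma_n\cap f_n^{-1}(P_n)\subset\mathring K_n$.
\item[(b$_n$)] $\pi_1(P_n)\cup x(K_n\cup F_n)\subset\D_{r_n}$, and $|x|>r_n$ on $S\setminus\Pi_n$.
\item[(c$_n$)] $K_{n-1}\subset\mathring K_n$, and $|G_n-G_{n-1}|<\epsilon_n$ on $K_{n-1}$.
\item[(d$_n$)] $\Sigma_n\cap G_n^{-1}(\ol\B_{n-2})\subset\mathring K_{n-1}$.
\end{itemize}
Here $\epsilon_0=1$. For $n\ge1$, the number $\epsilon_n<\epsilon_{n-1}/2$ is chosen at the start of
step $n$, so small that every holomorphic map $X\to\C^2$ within $2\epsilon_n$ of $G_{n-1}$ on $K_{n-1}$
is an injective immersion on $K_{n-2}$ (with $K_{-1}=\emptyset$).

To begin, take $K_0=\emptyset$, $\Phi_0=\Id$ and $r_0>\max_{\Sigma\setminus\Omega}|x|$. Only finitely many
points of $S$ satisfy $|x|\le r_0$, and the first part of Lemma \ref{puncture} turns them into poles.
Now assume that stage $n-1$ has been reached.

\emph{Creating tips.} Choose a core $M$ whose interior contains $K_{n-1}$, $S$ and the compact set
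$\Sigma_{n-1}\cap\{|x|\ge r_{n-1}\}\subset\Omega$. Apply Lemma \ref{open}, and call the new bordered domain
$\Sigma_n$. The poles are fixed by $\tau$, so the hypotheses of the theorem persist. If $\tau$ is close to
$\Id$ and $U$ is small, then (a$_{n-1}$) and (b$_{n-1}$) persist too. For the latter, note that
$F_n=\Sigma_n\setminus\Omega$ lies in a small neighborhood of $\Sigma_{n-1}\setminus\mathring M$. Note also
that $S\cap\{|x|>r_{n-1}\}$ is compact, because the remaining points of $S$ are isolated. As a map on the
abstract set $K_{n-1}$, the composition $\Phi_{n-1}\circ f_{n-1}$ changes arbitrarily little.

\emph{Pushing the boundary.} Apply Lemma \ref{push} with $P=P_{n-1}$, $K=K_{n-1}$ and a ball
$B\supset\Phi_{n-1}^{-1}(\ol\B_n)$. Denote the new pair by $f$, and put $\Phi=\Phi_{n-1}\circ\psi$. If
$\epsilon$ is small, then $\Phi\circ\Phi_{n-1}^{-1}$ moves the points of $\ol\B_{n-1}$ by less than $1$. By
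Brouwer's theorem the image of this ball contains $\ol\B_{n-2}$, that is,
$\Phi^{-1}(\ol\B_{n-2})\subset P_{n-1}$. Hence $G=\Phi\circ f$ satisfies, for small $\epsilon$,
\begin{equation}\label{eq:G}
\begin{gathered}
 |G-G_{n-1}|<\epsilon_n\ \text{ on }K_{n-1},\qquad |G|>n\ \text{ on }F_n,\\
 \Sigma_n\cap G^{-1}(\ol\B_{n-2})\subset\mathring K_{n-1},\qquad
 \pi_1(\Phi^{-1}(\ol\B_{n-2}))\subset\D_{r_{n-1}}.
\end{gathered}
\end{equation}

\emph{Adding poles.} Choose $r_n>r_{n-1}$ so that $\D_{r_n}$ contains $x(X_n)$ and
$\pi_1(\Phi^{-1}(\ol\B_n))$. Finitely many points of $S$ with $|x|\le r_n$ are not yet poles, and they all
satisfy $|x|>r_{n-1}$. Apply Lemma \ref{puncture} to them in turn with $r=r_{n-1}$, each time replacing
$(f,\Phi)$ by $(\wt f,\Phi\circ\kappa)$. This does not change the $\pi_1$-projections of preimages of balls
under $\Phi$.

We check that \eqref{eq:G} can be preserved. The first two conditions concern compact sets on which
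$|x|<r_{n-1}$, so they are stable. For the third one, points with $|x|\ge r_{n-1}$ are excluded by the
fourth. For the other points, observe that $\Theta^{-1}(\Phi^{-1}(\ol\B_{n-2}))$ is arbitrarily close to the
compact set $\Phi^{-1}(\ol\B_{n-2})$. It therefore misses the closed set of finite values taken by $f$ on
$\Sigma_n\setminus\mathring K_{n-1}$.

Let $(f_n,\Phi_n)$ be the final pair. The compact set $\Sigma_n\cap f_n^{-1}(P_n)$ misses $F_n$ and $\Pi_n$,
and $|x|<r_n$ on it, so it lies in $X$. Let $K_n\subset X\cap\{|x|<r_n\}$ be a compact neighborhood of its
union with $X_n\cup K_{n-1}$. Then (a$_n$)--(d$_n$) hold, and the induction is complete.

By (c$_n$) and the choice of $\epsilon_n$, the maps $G_n$ converge locally uniformly to an injective
holomorphic immersion $G_\infty\colon X\to\C^2$, with $|G_\infty-G_n|<1$ on $K_n$. By (d$_n$) we have
$|G_\infty|>n-3$ on $K_n\setminus K_{n-1}$. So $G_\infty$ is proper.
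\end{proof}

\begin{proof}[Proof of Theorems \ref{general} and \ref{main}]
Let $V$ be a complementary disc of a core of $\Omega$. In a coordinate near $\ol V$, apply Lemma \ref{tip} to
$Z=V\setminus\Omega$. Cut $V$ out of $R$ and glue in the interior of the curve $\gamma_k(bV)$ by means of
$\gamma_k$, for some large $k$. This realizes $\Omega$ in a compact surface of genus $g$, again called $R$,
with a hole $H$ that has a tip. Put $\Sigma=R\setminus H$.

If $g=0$, choose the coordinate $\zeta$ on $R=\P^1$ so that $\{0,\infty\}\setminus H$ is exactly the set of
accumulation points of $S$, and take $f=(\zeta+1/\zeta,\zeta)$. If $g=1$, place the origin of the torus at the
accumulation point of $S$, or in $H$ if there is none, and take $f=(\wp,\wp')$. In both cases Theorem
\ref{model} applies. This proves Theorem \ref{general}. Theorem \ref{main} follows, since a boundary
component which is not a point is not weak.
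\end{proof}

\section{Complements of Cantor sets}\label{sec:cantor}

The following criterion is due to Gr\"otzsch; see \cite{Oikawa}. We include the short proof.

\begin{lemma}\label{criterion}
Let $E\subset\C$ be a Cantor set, $\Omega=\P^1\setminus E$ and $c\in E$. Suppose that $\varrho\ge0$ is a square
integrable Borel function on $\C\setminus E$, and that $\int_\sigma\varrho\,|dz|\ge1$ for every sufficiently small
smooth Jordan curve $\sigma\subset\Omega$ surrounding $c$. Then $c$ is not weak.
\end{lemma}

\begin{proof}
Let $E\subset\D_a$. After adding a large constant to $\varrho$ on $\D_{2a}$, the inequality holds for all smooth
Jordan curves in $\Omega\cap\D_{2a}$ surrounding $c$. Exhaust $\Omega$ by finitely connected domains
$\Omega_k\Subset\Omega$ containing $\P^1\setminus\D_a$. The slit theorem gives conformal maps
$\rho_k(z)=1/z+O(z^{-2})$ of $\Omega_k$ onto discs $\D_{t_k}$ with finitely many concentric slits, where the outer
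circle corresponds to the complementary component containing $c$. By the Koebe distortion theorem,
$|\rho_k|\le b$ on $\P^1\setminus\D_{2a}$ with $b$ independent of $k$. So for all but finitely many
$t\in(b,t_k)$, the curve $\{|\rho_k|=t\}$ has $\varrho$-length at least $1$. The Cauchy--Schwarz inequality on
the circles $|w|=t$, integrated in $t$, gives
\[
 \frac1{2\pi}\log\frac{t_k}{b}\le\int_{\C\setminus E}\varrho^2\,dA .
\]
Hence a subsequence of $\rho_k$ converges to a bounded injective map $\rho$ on $\Omega$. It takes small Jordan
curves about $c$ to curves which surround $0$ and avoid the neighborhood $\rho(\P^1\setminus\D_a)$ of $0$. So
$\rho$ has no limit at $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cantor}]
By Theorem \ref{general} it suffices to show that almost every point of $C$, respectively $C\times C$, is not
weak. Let $I_i$ be the gaps of $C$ and $a_i$ their midpoints.

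(a) Let $\varrho_i(z)=2/(|z-a_i|\log(1/\ell_i))$ on the annulus $\ell_i<|z-a_i|<\sqrt{\ell_i}$, and $\varrho_i=0$
elsewhere. Then $\int\varrho_i^2\,dA=4\pi/\log(1/\ell_i)$, so $\varrho=\sup_i\varrho_i$ is square integrable. Since
$\sum\sqrt{\ell_i}<\infty$, almost every $c\in C\cap(0,1)$ is not an endpoint of a gap and satisfies
$|c-a_i|>\sqrt{\ell_i}$ for all large $i$. A small Jordan curve about such a point in $\C\setminus C$ meets a gap
$I_i$ with $i$ large, and it cannot stay in the disc $|z-a_i|\le\sqrt{\ell_i}$. It crosses the $i$-th annulus, so its
$\varrho$-length is at least $1$. Lemma \ref{criterion} applies.

(b) We have
\[
 \int_C\int_{I_i}\frac{ds\,dt}{|s-t|}\le2\ell_i\bigl(1+\log(1/\ell_i)\bigr).
\]
Hence $J(t)=\int_{[0,1]\setminus C}|s-t|^{-1}ds$ is finite for almost every $t\in C$. If $c=(t_1,t_2)\in C\times C$
is an interior point of the unit square, then
\[
 \int_{[0,1]^2\setminus(C\times C)}\frac{dA(z)}{|z-c|^2}\le\pi J(t_1)+\pi J(t_2).
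\]
So for almost every $c$, Lemma \ref{criterion} applies with $\varrho=1/|z-c|$ on the square and $\varrho=0$ elsewhere.
\end{proof}

\section{Arbitrary surfaces with punctures}\label{sec:punctures}

This section is independent of the previous ones. Exhaust the open Riemann surface $X$ by connected,
$\cO(X)$-convex compact domains $K_n\subset\mathring K_{n+1}$, $n\ge1$, with real analytic boundaries. The next lemma
uses Bishop's device of adding high powers \cite{Bishop}.

\begin{lemma}\label{function}
There is $x\in\cO(X)$ such that, for every $n$, we have $|x|>n$ on $bK_n$ and at all critical points of $x$ in
$K_{n+1}\setminus\mathring K_n$.
\end{lemma}

\begin{proof}
Each of these conditions is stable under small perturbations near the compact set concerned. Starting from $x_1=2$,
it is therefore enough to do the following. Given $x_n\in\cO(X)$ with $|x_n|>n$ on $bK_n$, we approximate it near
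$K_n$ by $x_{n+1}\in\cO(X)$ such that $|x_{n+1}|>n+1$ on $bK_{n+1}$, and $|x_{n+1}|>n$ at its critical points in
$K_{n+1}\setminus\mathring K_n$.

Choose slightly larger domains of the same kind, $K_n\Subset\mathring K'$ and $K'\Subset\mathring K''$, with
$K''\subset\mathring K_{n+1}$ and $|x_n|>n$ on $K''\setminus\mathring K_n$. By Ahlfors \cite{Ahlfors}, every compact
bordered Riemann surface carries a nonconstant holomorphic function of modulus one on the boundary. Scaling such
functions and using Runge's theorem, we find $h_1,h_2\in\cO(X)$ with
\[
 |h_1|<1\text{ on }K',\quad|h_1|>1\text{ on }bK'',\quad|h_2|<1\text{ on }K'',\quad|h_2|>1\text{ on }bK_{n+1}.
\]
For large $m$ the function $h=h_1+h_2^m$ satisfies $|h|<1$ on $K'$ and $|h|>1$ on $bK''\cup bK_{n+1}$. After a slight
scaling, $dh\ne0$ on $K_{n+1}\cap\{|h|=1\}$.

The $\cO(X)$-convex set $W=K_{n+1}\cap\{|h|\le1\}$ is the disjoint union of the compact sets $W\cap K''$ and
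$W\setminus K''$. Choose $u\in\cO(X)$ close to $x_n$ on the first and to $n+1$ on the second. For small $\delta>0$ the
following hold on $K_{n+1}\setminus\mathring K_n$:
\[
 |u|>n+\delta\ \text{ where }|h|\le1+\delta,\qquad dh\ne0\ \text{ where }1-\delta\le|h|\le1+\delta .
\]
Put $x_{n+1}=u+h^N$. As $N\to\infty$, this tends to $u$ on $K'$, and to $\infty$ uniformly on $bK_{n+1}$ and on
$K_{n+1}\cap\{|h|\ge1+\delta\}$. At its critical points in $K_{n+1}\cap\{|h|\le1+\delta\}$ the term $h^N$ tends to $0$
uniformly: either $|h|\le1-\delta$ there, or $Nh^{N-1}=-du/dh$ is bounded. So a large $N$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discrete}]
Let $x$ be as in Lemma \ref{function}. The set $(K_{n+1}\setminus K_n)\cap\{|x|\le n\}$ is compact and misses
$bK_n\cup bK_{n+1}$, and $x$ makes it a finite unbranched covering of $\ol\D_n$. So it is a union, possibly empty, of
disjoint closed discs $D_{n,i}$, on each of which $x$ is injective. The set $K_n\cup\bigcup_iD_{n,i}$ is
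$\cO(X)$-convex. Fix a regular value $a_0\in\D$ of $x$. Using Runge's theorem inductively to approximate distinct large
constants on the discs, we obtain $y\in\cO(X)$ such that
\begin{itemize}
\item $y$ is injective on the finite set $K_1\cap x^{-1}(a_0)$;
\item for each $n$ the sets $y(D_{n,i})$ are pairwise disjoint, and $|y|>n+\max_{K_n}|y|$ on every $D_{n,i}$.
\end{itemize}
On $K_{n+1}\setminus K_n$ we have $\max(|x|,|y|)>n$, so $(x,y)$ is proper.

If $(x,y)$ identifies two distinct points with $|x|\le n$, then both lie in $K_n$. Otherwise let $m\ge n$ be the largest
index for which one of them lies in $K_{m+1}\setminus K_m$. That point is in some $D_{m,i}$, and the other one is in $K_m$
or in another disc $D_{m,i'}$; both cases are impossible. In particular, $y$ is injective on $x^{-1}(a_0)$. The critical
points of $x$ with $|x|\le n$ also lie in $K_n$.

The map $x\colon K_n\cap\{|x|<n\}\to\D_n$ is proper. The discriminant of $y$ with respect to it is holomorphic on $\D_n$
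and nonzero at $a_0$. It follows that the set $A\subset\C$, consisting of the critical values of $x$ and of the values over
which $y$ is not injective, is closed and discrete. So is $S=x^{-1}(A)\subset X$. Choose an entire function $q$ with zero
set $A$ and a number $b$ outside the countable set $y(S)$. Then
\[
 G=\Bigl(x,\ \frac{y-b}{q(x)}\Bigr)\colon X\setminus S\to\C^2
\]
is an injective immersion. If $G$ is bounded along a sequence $p_\nu$, then so is $(x,y)$, and a subsequence converges to
a point $p\in X$. If $p$ were in $S$, boundedness would force $y(p)=b$, which is excluded. Hence $G$ is proper.
\end{proof}

\end{document}
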